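\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{trace}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\Hc}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Ol}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Bondi mass in all dimensions]{On the positive mass theorem and the Penrose inequality for radiating hyperboloidal initial data sets in all dimensions}
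\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bondi energy-momentum of a radiating system satisfying the dominant energy condition is future causal in every spacetime dimension $n+1\geq4$, even or odd, without a spin assumption. This follows from a positive mass theorem for hyperboloidal initial data with radiative asymptotics of any order $\tau>\frac{n-2}{2}$. Gravitational waves have order $\frac{n-1}{2}$, and the usual theory requires $\tau>\frac n2$. For $n\geq4$ we use Jang's equation to show that the energy vanishes only for slices of Minkowski space. We also deduce the sharp Penrose inequality for the Bondi mass, in all dimensions, from its asymptotically flat counterpart.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Bondi mass measures the energy that remains in an isolated gravitational system after some of it has been carried away by radiation. Its positivity says that the system cannot radiate more energy than it has. This is the analogue at null infinity of the Positive Mass Theorem, and both are statements about initial data sets $(M^n,g,k)$ that satisfy the dominant energy condition.

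For asymptotically flat data the theorem is due to Schoen and Yau \cite{SY79,SY81} when $n=3$, to Witten \cite{Wit81} when $M^n$ is spin, and to Eichmair \cite{Eic13} and Eichmair, Huang, Lee and Schoen \cite{EHLS16} when $n\leq7$. Following the work of Brendle and Wang \cite{BW26a} it is now available in all dimensions, see \cite{BW26b}, \cite{HKLZ26} and \cite{Tsa26}.

A slice that ends at null infinity is modeled on the unit hyperboloid of Minkowski space, where $g$ and $k$ both equal the hyperbolic metric $b$. For such data, Jang's equation was used to prove the positive mass theorem by Sakovich \cite{Sak21} for $n=3$, by Lundberg \cite{Lun23} for $4\leq n\leq7$, and by Hirsch, Khuri, Lesourd and Zhang \cite{HKLZ26} for all $n$. These works assume that $g-b$ and $k-b$ decay like $r^{-\tau}$ with $\tau>\frac n2$, as the flux integrals of \cite{CH03} require. A gravitational wave, however, perturbs the slice at order $r^{-(n-1)/2}$. The cited theorems therefore do not apply to a system that is radiating.

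For radiating systems with $n=3$, a proof by Jang's equation was outlined in \cite{SY82} (see also \cite{HYZ06}), and spinorial proofs were given in \cite{HP82}, \cite{LV82} and \cite{CJL04}. When $n>3$ the radiation is much larger than the mass term, which is of order $r^{2-n}$. The Bondi mass was defined by Hollands and Ishibashi \cite{HI05} in even spacetime dimensions, and by Tanabe, Kinoshita and Shiromizu \cite{TKS11} in all dimensions. Hollands and Thorne \cite{HT15} proved its positivity for vacuum spin spacetimes of even dimension with a smooth conformal infinity. To our knowledge the problem has remained open in odd spacetime dimensions, and in the non-spin case in every dimension above four.

In this work we settle both cases. We introduce a class of \emph{radiative asymptotics} (Definition \ref{DefRadiative}) that requires no conformal compactification, no expansion in powers of $r$ and no vacuum equations. The associated mass vector $(E,\vec P)$ is the Bondi energy-momentum on slices of Bondi--Sachs spacetimes, and is the mass vector of \cite{Lun23} for Wang's asymptotics.

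\begin{theorem}\label{ThmMain}
Let $(M^n,g,k)$, $n\geq3$, be an initial data set without boundary that has radiative asymptotics of order $\tau>\frac{n-2}{2}$ and satisfies $\mu\geq|J|_g$. Then $E\geq|\vec P|$.

If moreover $n\geq4$ and $E=0$, then $(M^n,g)$ is isometric to an entire spacelike graph in Minkowski space whose second fundamental form is $k$.
\end{theorem}

If there is a black hole, the bound improves to the Penrose inequality. Let $\Ac$ be the least area needed to enclose $\partial M^n$, and let $\omega_{n-1}$ be the area of the unit sphere.

\begin{theorem}\label{ThmPenrose}
Let $(M^n,g,k)$, $n\geq3$, have radiative asymptotics of order $\tau>\frac{n-2}{2}$ and satisfy $\mu\geq|J|_g$. Suppose that $\partial M^n$ is non-empty and weakly outer trapped, with $\Ac>0$. Then $E>|\vec P|$ and
\begin{equation}\label{EqPenrose}
\sqrt{E^2-|\vec P|^2}\geq\frac12\Big(\frac{\Ac}{\omega_{n-1}}\Big)^{\frac{n-2}{n-1}}.
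\end{equation}
\end{theorem}

Equality holds for hyperboloidal slices of the Schwarzschild exterior. Here is the resulting statement for spacetimes.

\begin{corollary}\label{CorBondi}
Consider a spacetime of dimension $n+1\geq4$ that satisfies the dominant energy condition and has the Bondi--Sachs asymptotics of \cite{TKS11}, recalled in Appendix \ref{AppBondi}. Let $M^n$ be an orientable spacelike hypersurface which, outside a compact set, is given by $u=u_0+\sqrt{1+r^2}-r$. If $\partial M^n=\emptyset$, then the Bondi energy-momentum at retarded time $u_0$ is future causal. If $\partial M^n$ is as in Theorem \ref{ThmPenrose}, then it satisfies \eqref{EqPenrose}.
\end{corollary}

To prove the inequalities we cut the data along a large sphere $\Sigma$ of area radius $r$ and attach an asymptotically flat end. The geometry of $\Sigma$ differs from that of a round sphere in Minkowski space by an amount $\eps=\Ol(r^{-\tau})$, which may be far larger than the mass term. We construct an extension whose ADM energy-momentum depends only on the lowest spherical harmonics of this deviation, up to an error $\Ol(r^{n-2}\eps^2)$. For a gravitational wave the error is $\Ol(r^{-1})$ in every dimension. The two pieces meet at a hyperbolic angle of about $\log r$, and we smooth this crease locally while keeping the dominant energy condition. Jang's equation is needed only for rigidity. There we avoid proving that the Jang graph is asymptotically flat, which is a major step in \cite{Sak21} and \cite{Lun23}, and use a volume bound instead.

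Several of the ideas come from earlier work. The extension is a linearized form of the quasi-spherical metrics of \cite{Bar93} and \cite{ST02}, and our energy and momentum of a sphere are modeled on \cite{LY06} and \cite{CWY11}. Corners were smoothed in \cite{Mia02} and \cite{JW26}, and creases were treated with spinors in \cite{KKL25}. Hyperbolic ends were replaced by flat ones in \cite{CD19}, and an end replacement leading to \eqref{EqPenrose} for three-dimensional data with the classical decay was given in \cite{OAI26b}. The rigidity proof uses the boundary inequality of \cite{LY06} and the shielding principle of \cite{LUY21} and \cite{LLU23}, which was combined with Jang's equation in \cite{BW26b}.

Theorem \ref{ThmPenrose} depends on the asymptotically flat Penrose inequality of the preprint \cite{OAI26a}, and Theorem \ref{ThmMain} does not. We do not treat the null case $E=|\vec P|\neq0$, rigidity for $n=3$, or the non-spherical infinities allowed in \cite{HT15}.

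Section \ref{SecPrelim} fixes notation and states the results that we quote. The extension is constructed in Section \ref{SecExtension} and attached in Section \ref{SecCrease}. Sections \ref{SecBarriers}, \ref{SecDirichlet} and \ref{SecConformal} prepare for the rigidity statement, and deal in turn with barriers, the regularized Jang equation and the conformal structure of its graph. The main theorems are proven in Section \ref{SecPMT}. The appendices identify the mass vector for Wang's and for Bondi--Sachs asymptotics.

\section{Preliminaries}\label{SecPrelim}

\subsection{Initial data sets and their masses}

An \emph{initial data set} $(M^n,g,k)$ is a smooth, connected, orientable Riemannian manifold of dimension $n\geq3$, possibly with compact boundary, together with a smooth symmetric $(0,2)$-tensor $k$. We set
\[
2\mu=R_g+(\tr^gk)^2-|k|_g^2,\qquad J=\diver^g\big(k-(\tr^gk)g\big).
\]
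The \emph{dominant energy condition} is $\mu\geq|J|_g$. We write $\Omega$ for the round metric of $\Sph$, $x^i$ for the coordinate functions on $\Sph\subset\mathbb R^n$, and $b=(1+r^2)^{-1}dr^2+r^2\Omega$.

Let $\Sigma$ be a closed hypersurface with unit normal $\nu$ pointing towards infinity. We denote by $\sigma$ its metric and by $H=\diver^\Sigma\nu$ its mean curvature, and we put $K=\tr^\sigma k$ and $\beta=k(\nu,\cdot)|_{T\Sigma}$. We call $\Sigma$ \emph{weakly outer trapped} if $H+K\leq0$, and \emph{untrapped} if $H>|K|$. In the latter case we define functions $\Hc>0$ and $\vartheta$ and a $1$-form $\alpha$ by
\begin{equation}\label{EqFrame}
H=\Hc\cosh\vartheta,\qquad K=\Hc\sinh\vartheta,\qquad \beta=\alpha+d\vartheta.
\end{equation}
In a spacetime, $\Hc$ is the length of the mean curvature vector of $\Sigma$, and $\alpha$ is the connection form of the normal bundle in the frame that this vector determines.

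\begin{definition}\label{DefSphere}
Let $\Sigma$ be untrapped and parametrized by $\Sph$, and define $r_\Sigma$ by $|\Sigma|=\omega_{n-1}r_\Sigma^{n-1}$. We set
\begin{align*}
\eps(\Sigma)&=\|r_\Sigma^{-2}\sigma-\Omega\|_{C^4}+\|r_\Sigma\Hc-(n-1)\|_{C^2}+\|\alpha\|_{C^2},\\
E(\Sigma)&=\frac1{(n-1)\omega_{n-1}}\int_\Sigma\Big(\frac{n-1}{r_\Sigma}-\Hc\Big)d\mu^\sigma,\\
P^i(\Sigma)&=\frac{r_\Sigma^{n-2}}{(n-1)\omega_{n-1}}\int_{\Sph}x^i\diver^\Omega\alpha\,d\mu^\Omega,
\end{align*}
where the norms are those of $(\Sph,\Omega)$.
\end{definition}

\begin{definition}\label{DefRadiative}
Let $\tau>\frac{n-2}2$. A complete initial data set has \emph{radiative asymptotics of order $\tau$} if the complement of a compact set is diffeomorphic to $(r_*,\infty)\times\Sph$ in such a way that
\begin{enumerate}
\item $|g-b|_b+|\nabla^bg|_b+|k-b|_b=\Ol(r^{-\tau})$;
\item the coordinate spheres $S_r$ are untrapped for large $r$, and $\eps(S_r)=\Ol(r^{-\tau})$;
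\item the limit $(E,\vec P)=\lim_{r\to\infty}\big(E(S_r),\vec P(S_r)\big)$ exists.
\end{enumerate}
We call $(E,\vec P)$ the \emph{mass vector}.
\end{definition}

Slices of Bondi--Sachs spacetimes are of this type with $\tau=\frac{n-1}2$, see Proposition \ref{PropBondi}.

We call a complete initial data set \emph{asymptotically flat} if, outside a compact set, it has Cartesian coordinates with radius $\rho$ in which
\[
g-\delta=\Ol_\infty(\rho^{2-n}),\qquad k=\Ol_\infty(\rho^{1-n}),\qquad \mu,J=\Ol_\infty(\rho^{-n-1}).
\]
The subscript means that each derivative gains a factor $\rho^{-1}$. The ADM energy and momentum are
\begin{align*}
E_{ADM}&=\frac1{2(n-1)\omega_{n-1}}\lim_{\rho\to\infty}\int_{S_\rho}(\diver^\delta g-d\tr^\delta g)(\partial_\rho)\,d\mu^\delta,\\
P^i_{ADM}&=\frac1{(n-1)\omega_{n-1}}\lim_{\rho\to\infty}\int_{S_\rho}\big(k-(\tr^gk)g\big)(\partial_i,\partial_\rho)\,d\mu^\delta.
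\end{align*}
If $\partial M^n\neq\emptyset$, the \emph{enclosing area} $\Ac$ is the infimum of $|\partial G\setminus\partial M^n|$ over the compact smooth domains $G$ that contain a neighbourhood of $\partial M^n$. We quote the following two results, for the strong decay just described.

\begin{theorem}[{\cite[Theorem 1.2]{HKLZ26}}]\label{ThmAF}
An asymptotically flat initial data set without boundary, with $n\geq3$ and $\mu\geq|J|_g$, satisfies $E_{ADM}\geq|\vec P_{ADM}|$.
\end{theorem}

\begin{theorem}[\cite{OAI26a}]\label{ThmAFPenrose}
Suppose that an asymptotically flat initial data set with $n\geq3$ and $\mu\geq|J|_g$ has non-empty weakly outer trapped boundary and $\Ac>0$. Then its ADM energy-momentum is future timelike and satisfies \eqref{EqPenrose}.
\end{theorem}

\subsection{Two forms of the constraint equations}

In Fermi coordinates along a hypersurface we write
\[
g=dt^2+\sigma_t,\qquad k=\kappa\,dt^2+dt\otimes\beta+\beta\otimes dt+p,
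\]
where $\beta$ and $p$ are tangential. With $A=\frac12\partial_t\sigma_t$, $H=\tr A$ and $K=\tr p$ we have
\begin{equation}\label{EqFermi}
\begin{split}
2\mu&=-2\partial_tH+2\kappa K+R_{\sigma_t}-|A|^2-H^2+K^2-|p|^2-2|\beta|^2,\\
J(\partial_t)&=-\partial_tK+\kappa H+\diver\beta-\langle A,p\rangle,\\
J^\top&=\partial_t\beta-d\kappa+H\beta+\diver p-dK.
\end{split}
\end{equation}
Here $d$, $\diver$, the traces and the norms are those of the level sets of $t$.

For the conformally related data $(\tilde g,\tilde k)=(e^{2\psi}g,e^\psi k)$ we have
\begin{equation}\label{EqConformal}
\begin{split}
e^{2\psi}\tilde\mu&=\mu-(n-1)\Big(\Delta^g\psi+\frac{n-2}2|d\psi|_g^2\Big),\\
e^{2\psi}|\tilde J|_{\tilde g}&=\big|J+(n-1)k(\nabla\psi,\cdot)\big|_g.
\end{split}
\end{equation}

\subsection{Jang's equation}

To a function $f$ on $M^n$ we associate
\[
W=\sqrt{1+|df|_g^2},\qquad \hat g=g+df\otimes df,\qquad \hat A=\frac{\Hess^gf}{W},
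\]
and the $1$-form
\begin{equation}\label{EqQ}
q=(\hat A-k)\Big(\frac{\nabla f}W,\cdot\Big)=d\log W-k\Big(\frac{\nabla f}W,\cdot\Big).
\end{equation}
Thus $\hat g$ and $\hat A$ are the fundamental forms of the graph of $f$ in $M^n\times\mathbb R$. Jang's operator is
\[
\J(f)=\tr^{\hat g}(\hat A-k)=\diver^g\Big(\frac{\nabla f}W\Big)-\tr^{\hat g}k.
\]
For a metric $\gamma$ and a $1$-form $X$ we put
\[
\Sc(\gamma,X)=R_\gamma+2\diver^\gamma X-2|X|_\gamma^2.
\]
With $\J=\J(f)$, the Schoen--Yau identity \cite{SY81} (see also \cite{BW26b}) reads
\begin{equation}\label{EqSY}
\Sc(\hat g,q)=2\Big(\mu-\frac{J(\nabla f)}W\Big)+|\hat A-k|^2_{\hat g}+\frac{2\langle d\J,df\rangle_g}W+\J^2+2\J\tr^{\hat g}k.
\end{equation}
Since $\hat g\leq W^2g$ and $d\mu^{\hat g}=Wd\mu^g$, every $1$-form $\xi$ satisfies
\begin{equation}\label{EqNorms}
|\xi|^2_{\hat g}\,d\mu^{\hat g}\geq W^{-1}|\xi|_g^2\,d\mu^g.
\end{equation}

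\section{An asymptotically flat extension}\label{SecExtension}

In this section we extend a nearly round sphere to an asymptotically flat end $\Ec=[1,\infty)\times\Sph$. We solve the linearized constraint equations and add enough matter to dominate the quadratic terms.

\begin{proposition}\label{PropExtension}
There are constants $\eps_0,C>0$, depending only on $n$, with the following property. Let $\Sigma$ be as in Definition \ref{DefSphere}, and let $0<\eps\leq\eps_0$ satisfy $\eps(\Sigma)\leq\eps$. Then $\Ec$ carries asymptotically flat data $(g^+,k^+)$ such that
\begin{enumerate}
\item $\partial\Ec$ has metric $\sigma$, and there $H^+=\Hc$, $K^+=0$ and $\beta^+=\alpha$;
\item $\mu^+>|J^+|$ and $R_{g^+}>0$ on $\Ec$;
\item $|E_{ADM}-E(\Sigma)|\leq Cr_\Sigma^{n-2}\eps^2$ and $\vec P_{ADM}=-\vec P(\Sigma)$;
\item $|r_\Sigma^{-2}g^+-\delta|_\delta\leq C\eps$, and the radial projection $\Ec\to\partial\Ec$ is $(1+C\eps)$-Lipschitz.
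\end{enumerate}
\end{proposition}

\begin{proof}
By scaling we may assume that $r_\Sigma=1$. Fix a cutoff function $\chi_0(\rho)$ that equals $1$ near $\rho=1$ and vanishes for $\rho\geq2$, and put
\[
\sigma_\rho=\Omega+\chi_0(\rho)(\sigma-\Omega),\qquad \bar g=d\rho^2+\rho^2\sigma_\rho.
\]
The scalar curvature $\bar R$ of $\bar g$ vanishes for $\rho\geq2$, and $\|\bar R(\rho,\cdot)\|_{C^2}\leq C\eps$. Its linearization at $\sigma=\Omega$ is a rotation invariant differential operator applied to $\sigma-\Omega$. The integral of this linearization over $\Sph$ is therefore a multiple of $\int\tr^\Omega(\sigma-\Omega)\,d\mu^\Omega$, which is $\Ol(\eps^2)$ because $\sigma$ and $\Omega$ have the same area. Hence
\begin{equation}\label{EqMeanR}
\int_{\Sph}\bar R(\rho,\cdot)\,d\mu^\Omega=\Ol(\eps^2).
\end{equation}

Let $\Lambda\geq1$ be a constant to be chosen, and assume that $\Lambda\eps\leq1$. Until $\Lambda$ is fixed, all other constants are independent of it. Let $m(\rho,\theta)$ solve
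\begin{equation}\label{EqHeat}
(n-1)\rho\,\partial_\rho m-\Delta^\Omega m=-\frac12\rho^n\bar R+\frac{\Lambda\eps^2}\rho,\qquad m(1,\cdot)=\frac{n-1}\Hc-1.
\end{equation}
This is the heat equation on $\Sph$ with time $\frac{\log\rho}{n-1}$. The heat semigroup commutes with rotations, so by the maximum principle it is uniformly bounded on $C^2(\Sph)$. Duhamel's formula and the equation give
\[
\|m(\rho,\cdot)\|_{C^2}+|\rho\,\partial_\rho m|\leq C\eps.
\]
The first non-zero eigenvalue of $\Sph$ is $n-1$, so $m=m_\infty+\Ol_\infty(\rho^{-1})$ for a constant $m_\infty$.

We define
\[
N=1+\rho^{2-n}m,\qquad g^+=N^2d\rho^2+\rho^2\sigma_\rho.
\]
Then (4) holds, and the mean curvature of $\partial\Ec$ is $(n-1)/N=\Hc$. Let $R_\rho$ and $\Delta_\rho$ be the scalar curvature and the Laplacian of $\rho^2\sigma_\rho$, and let $\bar H$ be the mean curvature of $S_\rho$ in $\bar g$. Then
\begin{align*}
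R_{g^+}&=R_\rho-\frac{2\Delta_\rho N}N+\frac{\bar R-R_\rho}{N^2}+\frac{2\bar H\partial_\rho N}{N^3}\\
&=\bar R+2\rho^{-n}\big((n-1)\rho\,\partial_\rho m-\Delta^\Omega m\big)+\Ol(\eps^2\rho^{2-2n})\\
&=2\Lambda\eps^2\rho^{-n-1}+\Ol(\eps^2\rho^{2-2n}).
\end{align*}

Next we set
\[
\pi=\rho^{1-n}\Big(N(d\rho\otimes\alpha+\alpha\otimes d\rho)-(1-\rho^{-1})(\diver^\Omega\alpha)N^2d\rho^2\Big)
\]
and $k^+=\pi-\frac{\tr\pi}{n-1}g^+$, so that $J^+=\diver^{g^+}\pi$. On $\partial\Ec$ we have $\tr\pi=0$, and (1) follows. In the Euclidean metric, the divergence of a tensor $a\,d\rho^2+d\rho\otimes\xi+\xi\otimes d\rho$ with tangential $\xi$ has radial and tangential parts
\[
\rho^{1-n}\partial_\rho(\rho^{n-1}a)+\rho^{-2}\diver^\Omega\xi\qquad\text{and}\qquad\rho^{1-n}\partial_\rho(\rho^{n-1}\xi).
\]
So $J^+$ would vanish if $N$ were $1$ and $\sigma_\rho$ were $\Omega$. Consequently
\[
|J^+|+|k^+|^2=\Ol(\eps^2\rho^{2-2n}).
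\]
Since $2n-2\geq n+1$, we obtain (2) by first fixing $\Lambda=\Lambda(n)$ large and then $\eps_0$ small.

Finally, $N=1+m_\infty\rho^{2-n}+\Ol_\infty(\rho^{1-n})$, so the data are asymptotically flat with $E_{ADM}=m_\infty$. Integrating \eqref{EqHeat} over $\Sph$ and using \eqref{EqMeanR}, we find
\[
m_\infty=\frac1{\omega_{n-1}}\int_{\Sph}\Big(\frac{n-1}\Hc-1\Big)d\mu^\Omega+\Ol(\eps^2)=E(\Sigma)+\Ol(\eps^2).
\]
Also $\rho^{n-1}\pi(\partial_i,\partial_\rho)\to-x^i\diver^\Omega\alpha$ as $\rho\to\infty$. This proves (3).
\end{proof}

\section{Smoothing the crease}\label{SecCrease}

The original data and the extension induce the same $\sigma$, $\Hc$ and $\alpha$ on $\Sigma$, but the angle $\vartheta$ in \eqref{EqFrame} jumps to zero. We now turn through this angle inside a thin strip.

\begin{proposition}\label{PropCrease}
Let $(D,g,k)$ be a compact initial data set with $\mu\geq|J|_g$, and let $\Sigma$ be a component of $\partial D$ to which Proposition \ref{PropExtension} applies. For all small $\delta>0$ there are smooth asymptotically flat data $(g_\delta,k_\delta)$ on $D\cup_\Sigma\Ec$ that satisfy the dominant energy condition and agree with $(g,k)$ on $D$ outside the $\delta$-neighbourhood of $\Sigma$. As $\delta\to0$, the metrics $g_\delta$ converge uniformly to $g$ on $D$ and to $g^+$ on $\Ec$, and the ADM energy-momentum converges to that of $(g^+,k^+)$.
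\end{proposition}

\begin{proof}
Fermi coordinates on the two sides identify a neighbourhood of $\Sigma$ with $[-t_0,t_0]\times\Sigma$. The two data sets are $(dt^2+\sigma^\pm_t,k^\pm)$ for $\pm t\geq0$, and we extend $\sigma_t^-$ and $k^-$ smoothly to $t>0$. Fix a smooth non-decreasing function $\chi(s)$ with $\chi=0$ for $s\leq0$ and $\chi=1$ for $s\geq1$. Fix also a cutoff function $\eta(t)\geq0$ that equals $1$ for $t\leq t_0/2$ and vanishes near $t_0$. On $\mathbb R\times\Sigma$ we define
\begin{align*}
\Theta&=(1-\chi(s))\vartheta,\\
a&=\frac2{n-1}\Big(\int_0^s\Hc\cosh\Theta\,ds'-s\big((1-\chi)\Hc\cosh\vartheta+\chi\Hc\big)\Big),\\
c&=\frac{\Hc}{n-1}\big(\sinh\Theta-(1-\chi)\sinh\vartheta\big).
\end{align*}
Both $a$ and $c$ vanish for $s\leq0$. For $s\geq1$ we have $c=0$ and $\partial_sa=0$. With $s=t/\delta$ we put
\begin{align*}
g'&=dt^2+(1-\chi)\sigma_t^-+\chi\sigma_t^+ +\delta\,\eta(t)\,a\,\sigma,\\
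k'&=(1-\chi)k^-+\chi k^+ +\delta^{-1}\partial_s\Theta\,dt^2+c\,\sigma.
\end{align*}
These data are smooth, and they coincide with the given ones for $t\leq0$ and near $t=t_0$. On $\{\delta\leq t\leq t_0\}$ they differ from $(g^+,k^+)$ by $\Ol(\delta)$ in $C^2$. Hence $\mu'-|J'|\geq c_0>0$ there, with $c_0$ independent of $\delta$.

In the strip $\{0\leq t\leq\delta\}$, the quantities $\sigma_t$, $A$, $\delta\kappa$, $\beta$ and $p$ associated with $(g',k')$ are smooth functions of $(s,\theta,\delta)$ up to $\delta=0$. By \eqref{EqFrame}, Proposition \ref{PropExtension}(1) and the choice of $a$ and $c$, their values at $\delta=0$ satisfy
\[
H=\Hc\cosh\Theta,\qquad K=\Hc\sinh\Theta,\qquad\beta=\alpha+d\Theta,\qquad\delta\kappa=\partial_s\Theta.
\]
By \eqref{EqFermi}, $\delta\mu'$, $\delta J'(\partial_t)$ and $\delta(J')^\top$ are also smooth up to $\delta=0$, where they equal
\[
-\partial_sH+K\partial_s\Theta,\qquad-\partial_sK+H\partial_s\Theta,\qquad\partial_s\beta-d\,\partial_s\Theta.
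\]
All three expressions vanish. Thus there is a constant $C_1$, independent of $\delta$, with
\[
\mu'-|J'|\geq-C_1,\qquad|H|+|k'|+n\leq C_1\delta^{-1}\qquad\text{on }\{|t|\leq\delta\}.
\]

We remove the remaining bounded violation by a conformal change. Let $L=2C_1$. Choose a smooth non-decreasing function $Y(s)$ that equals $e^{Ls}\chi(s+1)$ for $s\leq1$ and is constant for $s\geq2$. Then $Y'\geq LY$ for $s\leq1$, and $Y\geq1$ on $[0,1]$. Put
\begin{equation}\label{EqY}
y(t)=\delta\,\eta(t)\,Y(t/\delta),\qquad\psi(t)=-\int_{-\delta}^ty\,dt',
\end{equation}
extend $\psi$ by constants, and let $(g_\delta,k_\delta)=(e^{2\psi}g',e^\psi k')$. For small $\delta$ we have $0\leq y\leq1$, so \eqref{EqConformal} gives
\[
e^{2\psi}(\mu_\delta-|J_\delta|)\geq\mu'-|J'|+(n-1)\big(y'-(|H|+|k'|+n)y\big).
\]
On $\{|t|\leq\delta\}$ the last term is at least $(L-C_1)Y=C_1Y$. This is non-negative for $t\leq0$, where $\mu'\geq|J'|$, and it is at least $C_1$ for $0\leq t\leq\delta$. On $\{\delta\leq t\leq t_0\}$ both $H$ and $k'$ are bounded, so the last term is at least $-\Ol(\delta)$ and is absorbed by $c_0$. The dominant energy condition therefore holds everywhere. Beyond $t=t_0$ the data are a rescaling of $(g^+,k^+)$ by a constant $1+\Ol(\delta)$, and the remaining assertions follow.
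\end{proof}

\section{Barrier construction}\label{SecBarriers}

In Sections \ref{SecBarriers}--\ref{SecConformal}, $(M^n,g,k)$ is as in Theorem \ref{ThmMain} with $n\geq4$, so that $\tau>1$. As in \cite{MOM04}, \cite{Sak21} and \cite{Lun23}, we describe a radial function by the radial component of the unit normal to its graph. We need no angular correction, since it will suffice to know the solution up to a bounded error.

\begin{proposition}\label{PropBarriers}
There are $r_\pm>r_*$ and continuous functions $f_\pm(r)$ on $[r_\pm,\infty)$, smooth for $r>r_\pm$, such that
\begin{enumerate}
\item $f_\pm'(r)\to\mp\infty$ as $r\to r_\pm$;
\item $f_\pm-r$ is bounded;
\item $\mp\J(f_\pm)$ has a positive lower bound on every bounded subset of $\{r>r_\pm\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tau_1=\min\{\tau,2\}$ and fix $\tau'\in(1,\tau_1)$. Given a function $y(r)$ with values in $(0,2)$, define $f(r)$ by
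\[
f'=\frac{1-y}{\sqrt{y(2-y)(1+r^2)}}.
\]
Let $\nu$ be the unit normal of $S_r$ and let $v=\nu(f)/W$. Then
\[
\J(f)=\nu(v)+\tfrac12(1+v)(H-K)-\tfrac12(1-v)(H+K)-(1-v^2)k(\nu,\nu).
\]
We write $\Ol$ for terms bounded by $Cr^{-\tau_1}$, with $C$ independent of $y$. The function $\ell=|dr|_g/\sqrt{1+r^2}$ satisfies $\ell=1+\Ol$ and $\nu(\ell)=\Ol$, and $\nu(f)=\ell(1-y)/\sqrt{y(2-y)}$. It follows that
\[
1-v=y(1+\Ol),\qquad1+v=(2-y)(1+\Ol),\qquad\nu(v)=-ry'(1+\Ol)+y\,\Ol.
\]
Conditions (1) and (2) of Definition \ref{DefRadiative} give $k(\nu,\nu)=1+\Ol$ and
\[
H+K=2(n-1)(1+\Ol),\qquad H-K=\frac{\Hc^2}{H+K}=\frac{n-1}{2r^2}(1+\Ol).
\]
If we substitute $y=\frac1{2r^2}+Z$, the terms of order $r^{-2}$ cancel and we obtain
\begin{equation}\label{EqBarrierODE}
\J(f)=-rZ'-(n+1-Z)Z+\big(r|Z'|+|Z|+r^{-2}\big)\Ol.
\end{equation}

For $r\geq r_0$ let $s=(r_0/r)^{2+\tau'}$, and take
\[
Z_-=-\frac s{2r_0^2},\qquad Z_+=\frac{4s}{1+s}.
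\]
In both cases the error term in \eqref{EqBarrierODE} is at most $Cr_0^{-\tau_1}|Z_\pm|$. For $Z_-$ the other terms add up to at least $(n-1-\tau')|Z_-|$. For $Z_+\in(0,2]$ they add up to
\[
\Big(\tau'+1-n+\frac{2-\tau'}4Z_+\Big)Z_+\leq-\Big(n-2-\frac{\tau'}2\Big)Z_+.
\]
So (3) holds when $r_0$ is large. Let $r_-=r_0$, where $y_-=0$, and let $r_+>r_0$ be the radius where $y_+=2$. These values are attained with non-zero derivative, so $f'_\pm$ is integrable near $r_\pm$ and (1) holds. Finally $y_\pm=\frac1{2r^2}(1+\Ol(r^{-\tau'}))$, hence $f_\pm'=1+\Ol(r^{-\tau'})$. Since $\tau'>1$, this gives (2).
\end{proof}

\section{The regularized Jang equation as a Dirichlet problem}\label{SecDirichlet}

Fix a sequence of large radii $r_j\to\infty$, and let $D_j$ be the compact region bounded by $\Sigma_j=S_{r_j}$. Since $\Sigma_j$ is untrapped, the problem
\begin{equation}\label{EqDirichlet}
\J(f)=\lambda(f-r_j)\quad\text{in }D_j,\qquad f=r_j\quad\text{on }\Sigma_j
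\end{equation}
has a smooth solution for each $\lambda>0$, and this solution satisfies $\lambda|f-r_j|\leq\sup|\tr^gk|$. See \cite{AEM11} or \cite[Proposition 4.4]{Lun23}; the proof does not depend on the dimension. In particular $\diver^g(\nabla f/W)$ is bounded independently of $j$ and $\lambda$.

\begin{lemma}\label{LemDirichlet}
Let $f$ solve \eqref{EqDirichlet}.
\begin{enumerate}
\item If $\lambda$ is small enough, depending on $j$, then $|f-r|\leq C$ on $\{r_+\leq r\leq r_j\}$, where $C$ is independent of $j$ and $\lambda$.
\item The outward unit normal $\hat\nu$ and the mean curvature $\hat H$ of $\Sigma_j$ in $(D_j,\hat g)$ satisfy $\hat H-q(\hat\nu)\geq\Hc$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $F_\pm=f_\pm-f_\pm(r_j)+r_j$. A positive maximum of $f-F_+$ on $\{r_+\leq r\leq r_j\}$ cannot lie on $\Sigma_j$, and by Proposition \ref{PropBarriers}(1) it cannot lie on $S_{r_+}$. At an interior maximum we would have
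\[
\lambda(F_+-r_j)<\lambda(f-r_j)=\J(f)\leq\J(f_+),
\]
which contradicts Proposition \ref{PropBarriers}(3) for small $\lambda$. So $f\leq F_+$, and likewise $f\geq F_-$. This proves (1).

Assertion (2) is the inequality of \cite{LY06}. Let $z=\nu(f)$. Since $f$ is constant on $\Sigma_j$, we have $\hat\nu=\nu/W$, $\hat H=H/W$ and $q(\hat\nu)=zW^{-2}(\hat A-k)(\nu,\nu)$. On $\Sigma_j$ the equation reads
\[
W^{-2}(\hat A-k)(\nu,\nu)+zH/W-K=0.
\]
As $W^2=1+z^2$, we conclude that $\hat H-q(\hat\nu)=WH-zK\geq\sqrt{H^2-K^2}$.
\end{proof}

Let $(\Ec_j,g_j^+)$ be the Riemannian manifold that Proposition \ref{PropExtension} associates with $\Sigma_j$ and $\eps=\eps(\Sigma_j)+r_j^{-\tau}$. Its ADM energy $E_j$ tends to $E$, because $2\tau>n-2$. We now attach $\Ec_j$ to the Jang graph. The region where $\lambda(f-r_j)$ is not small lies far from $\Sigma_j$ in the metric $\hat g$, and we shield it by a function $\Phi$.

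\begin{proposition}\label{PropShield}
For each $j$ there is a solution $f_j$ of \eqref{EqDirichlet} with $\lambda\leq r_j^{-2}$ that satisfies Lemma \ref{LemDirichlet}(1), and on $M_j=D_j\cup\Ec_j$ there are a smooth metric $\gamma_j$, a $1$-form $X_j$ and a function $\Phi_j$, the last two smooth and compactly supported, with the following properties. Let $D_j'=D_j\setminus\{r>r_j/2\}$.
\begin{enumerate}
\item $\gamma_j=\hat g_j$ on $D_j$, $\frac12g_j^+\leq\gamma_j\leq2g_j^+$ on $\Ec_j$, and $\gamma_j=g_j^+$ near infinity.
\item $X_j=q_j$ on $D_j'$, and $\Phi_j$ is constant on $\{|f_j-r_j|\leq2r_j\}\subset D_j$.
\item The function $\Sc(\gamma_j,X_j)+\Phi_j^2-2|d\Phi_j|_{\gamma_j}$ is non-negative on $M_j$, and it is at least $|\hat A_j-k|^2_{\hat g_j}$ on $D_j'$.
\end{enumerate}
\end{proposition}

\begin{proof}
We mostly omit the index $j$. Since $R_{g^+}>0$, there are a small constant $\Phi_0>0$ and a function $\Phi$ on $\Ec$ with $\Phi=\Phi_0$ for $\rho\leq2$, $\Phi=0$ for $\rho\geq3$ and $2|d\Phi|\leq R_{g^+}$. Let $\Lambda_0=1+\sqrt n\sup|k|_g$, which bounds $|\tr^{\hat g}k|$, and let $T=2r_j+10/\Phi_0$. We choose $\lambda$ so small that in addition $2\Lambda_0\lambda T\leq\Phi_0^2/4$. By \eqref{EqSY} and the dominant energy condition,
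\[
\Sc(\hat g,q)-|\hat A-k|_{\hat g}^2\geq
\begin{cases}-\Phi_0^2/4&\text{where }|f-r_j|\leq T,\\-\Lambda_0^2&\text{on all of }D_j.\end{cases}
\]
The solution of $4h'=h^2$ with initial value $\Phi_0$ blows up after time $4/\Phi_0$. So there is a smooth non-decreasing function $h$ on $[0,\infty)$ with $h=\Phi_0$ on $[0,2r_j]$, $4h'\leq h^2$ and $h(T)\geq2\Lambda_0$. On $D_j$ we put $\Phi=h(|f-r_j|)$. Since $|df|_{\hat g}\leq1$, we have $\Phi^2-2|d\Phi|_{\hat g}\geq\Phi^2/2$, and therefore
\begin{equation}\label{EqSlack}
\Sc(\hat g,q)+\Phi^2-2|d\Phi|_{\hat g}\geq|\hat A-k|^2_{\hat g}+\Phi_0^2/4\qquad\text{on }D_j.
\end{equation}

It remains to join $(\hat g,q)$ to $(g^+,0)$. We take Fermi coordinates $dt^2+\sigma_t^\pm$ for the two metrics, on a collar where $\Phi=\Phi_0$, and extend $\sigma_t^-$ and $q$ smoothly to $t>0$. For $\gamma=dt^2+\sigma_t$ and $X=\xi\,dt+X^\top$ we have
\[
\Sc(\gamma,X)=-2\partial_t(H-\xi)+R_{\sigma_t}-|A|^2-H^2+2H\xi+2\diver X^\top-2|X|^2.
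\]
With $\chi=\chi(t/\delta)$ as in Section \ref{SecCrease}, let $\sigma_t=(1-\chi)\sigma_t^-+\chi\sigma_t^+$ and $X^\top=(1-\chi)q^\top$, and define $\xi$ by
\[
H-\xi=(1-\chi)\big(H_t^--q(\partial_t)\big)+\chi H_t^+.
\]
Since $\sigma_0^-=\sigma_0^+$, both $A$ and $\xi$ are bounded independently of $\delta$. By Lemma \ref{LemDirichlet}(2) and $\chi'\geq0$, the derivative $\partial_t(H-\xi)$ is bounded above. So $\Sc(\gamma,X)\geq-C_1$ on $\{0\leq t\leq\delta\}$, with $C_1$ independent of $\delta$.

Finally we add $y\,dt$ to $X$, with $y$ as in \eqref{EqY}. This changes $\Sc$ by $2y'+\Ol(\delta)$, where $y'\geq C_1$ on $[0,\delta]$ and $y'\geq-\Ol(\delta)$ elsewhere. For small $\delta$ the errors are absorbed by the term $\Phi_0^2/4$ in \eqref{EqSlack} where $t\leq0$, and by $\Phi^2=\Phi_0^2$ where $t\geq0$.
\end{proof}

\section{The conformal structure of the Jang graph}\label{SecConformal}

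We first turn Theorem \ref{ThmAF} into an integral estimate.

\begin{lemma}\label{LemConformal}
Let $\gamma$ be an asymptotically flat metric on a manifold without boundary. Let $X$, $\Phi$ and $V$ be smooth and compactly supported, with
\[
\Sc(\gamma,X)+\Phi^2-2|d\Phi|\geq V.
\]
Suppose that $\int(|d\varphi|^2+V\varphi^2)\,d\mu^\gamma\geq0$ for all compactly supported $\varphi$. Then there is a positive function $u$, tending to $1$ at infinity, such that
\begin{equation}\label{EqEnergy}
\int\big(2|du|^2+2|du+uX|^2+Vu^2\big)d\mu^\gamma\leq2(n-1)\omega_{n-1}E_{ADM}(\gamma).
\end{equation}
\end{lemma}

\begin{proof}
Let $V'=V+2|X|^2-2\diver X$. After an integration by parts, the left hand side of \eqref{EqEnergy} equals $\int(4|du|^2+V'u^2)\,d\mu^\gamma$. On compactly supported functions this quadratic form dominates the Dirichlet energy. So there is a solution of $4\Delta u=V'u$ with $u\to1$ at infinity. Testing the equation with the negative part of $u$ shows that $u\geq0$, and then $u>0$ by the strong maximum principle. Near infinity $u$ is harmonic, so $u=1-a\rho^{2-n}+\Ol_\infty(\rho^{3/2-n})$ for a constant $a$. The left hand side of \eqref{EqEnergy} is then $4(n-2)\omega_{n-1}a$.

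We apply \eqref{EqConformal} to the data $(\gamma,\frac{\Phi}{n-1}\gamma)$ with $\psi=\frac2{n-1}\log u$. This gives
\begin{align*}
2e^{2\psi}\tilde\mu&=\Sc(\gamma,X)-V+\frac n{n-1}\Phi^2+(n-1)|d\psi|^2,\\
2e^{2\psi}|\tilde J|&=2|d\Phi-\Phi\,d\psi|\leq2|d\Phi|+\frac1{n-1}\Phi^2+(n-1)|d\psi|^2.
\end{align*}
The new data thus satisfy the dominant energy condition. Their energy is $E_{ADM}(\gamma)-\frac{2(n-2)}{n-1}a$, and it is non-negative by Theorem \ref{ThmAF}.
\end{proof}

To use \eqref{EqEnergy} on a fixed compact set, we must carry the condition $u\to1$ inwards across $D_j$, where we know little about $\hat g_j$. The next lemma does this.

\begin{lemma}\label{LemRadial}
There is a constant $C$, independent of $j$, such that
\[
\Big(\int_{\Sph}|\varphi(r,\cdot)|\,d\mu^\Omega\Big)^2\leq C\int_{M_j}|d\varphi|^2_{\gamma_j}\,d\mu^{\gamma_j}
\]
for all $r\in[r_+,r_j]$ and all Lipschitz functions $\varphi$ on $M_j$ that tend to zero at infinity.
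\end{lemma}

\begin{proof}
For $s\geq r_+$ let $G_s=\{s\leq r\leq2s\}\cap D_j$. Its volume and its boundary area with respect to $g$ are $\Ol(s^{n-1})$, and $|f_j|\leq Cs$ on $G_s$ by Lemma \ref{LemDirichlet}(1). We use $W_j\leq1+|df_j|_g^2/W_j$ and integrate by parts. Since $\diver^g(\nabla f_j/W_j)$ is uniformly bounded, we obtain
\[
\int_{G_s}W_j\,d\mu^g\leq|G_s|+C\big(|\partial G_s|+|G_s|\big)\sup_{G_s}|f_j|\leq Cs^n.
\]
Summing over dyadic values of $s$, we see that the integral of $r^{2-2n}W_j$ over $G=\{r_+\leq r\leq r_j\}$ is bounded independently of $j$. Moreover
\begin{align*}
\int_{r_+}^{r_j}\!\!\int_{\Sph}|\partial_r\varphi|\,d\mu^\Omega dr&\leq C\int_Gr^{1-n}|d\varphi|_g\,d\mu^g\\
&\leq C\Big(\int_G\frac{|d\varphi|_g^2}{W_j}\,d\mu^g\Big)^{1/2}\Big(\int_Gr^{2-2n}W_j\,d\mu^g\Big)^{1/2}.
\end{align*}
By \eqref{EqNorms} this is at most $C\|d\varphi\|_{L^2(\gamma_j)}$. On $\Ec_j$ the metric $\gamma_j$ is uniformly equivalent to $r_j^2\delta$, so the Cauchy--Schwarz inequality bounds $\int_1^\infty\!\int_{\Sph}|\partial_\rho\varphi|\,d\mu^\Omega d\rho$ by the same quantity. The lemma follows by integrating along the radial curves.
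\end{proof}

\section{The positive mass theorem and the Penrose inequality}\label{SecPMT}

\subsection{Positivity; $E\geq|\vec P|$}

We prove a statement for compact regions, which involves no asymptotics.

\begin{theorem}\label{ThmQuasiLocal}
Let $(D,g,k)$ be a compact initial data set with $\mu\geq|J|_g$ whose boundary is an untrapped sphere $\Sigma$ with $\eps(\Sigma)\leq\eps_0$. Then
\begin{equation}\label{EqQuasiLocal}
E(\Sigma)\geq|\vec P(\Sigma)|-C(n)\,r_\Sigma^{n-2}\eps(\Sigma)^2.
\end{equation}
\end{theorem}

\begin{proof}
We apply Theorem \ref{ThmAF} to the data of Proposition \ref{PropCrease}, let $\delta\to0$, and use Proposition \ref{PropExtension}(3) with $\eps\to\eps(\Sigma)$.
\end{proof}

For $\Sigma=S_r$ the error in \eqref{EqQuasiLocal} is $\Ol(r^{n-2-2\tau})$, which tends to zero. This proves the first part of Theorem \ref{ThmMain}.

\begin{remark}
The error term has the optimal order. For the ellipsoid in $\mathbb R^n$ with semi-axes $(1+\eps)r,r,\dots,r$, the number $-E(\Sigma)$ is a multiple of the deficit in Minkowski's inequality, and this is comparable to $r^{n-2}\eps^2$ for small $\eps$.
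\end{remark}

\subsection{The Penrose inequality}

\begin{proof}[Proof of Theorem \ref{ThmPenrose}]
Let $D$ be the region between $\partial M^n$ and a large sphere $\Sigma=S_r$, and attach $\Ec$ with $\eps=\eps(S_r)+r^{-\tau}$. Let $G\subset D\cup\Ec$ be a compact domain that contains a neighbourhood of $\partial M^n$, and let $\Gamma=\partial G\setminus\partial M^n$. After a small perturbation $\Gamma$ is transversal to $\Sigma$. Every radial ray in $\Ec$ that starts in $\Sigma\cap G$ meets $\Gamma$. By Proposition \ref{PropExtension}(4), it follows that
\[
|\Sigma\cap G|\leq(1+C\eps)^{n-1}|\Gamma\cap\Ec|.
\]
The domain $G\cap D$ lies in $M^n$, and after its corners are rounded it competes in the definition of $\Ac$. Therefore
\[
\Ac\leq|\Gamma\cap D|+|\Sigma\cap G|\leq(1+C\eps)^{n-1}|\Gamma|.
\]
So the enclosing area of the metric $g_\delta$ of Proposition \ref{PropCrease} is at least $(1+C\eps)^{1-n}\Ac-o(1)$ as $\delta\to0$. The data are unchanged near $\partial M^n$, so Theorem \ref{ThmAFPenrose} applies to $(g_\delta,k_\delta)$. We let $\delta\to0$ and then $r\to\infty$. By Proposition \ref{PropExtension}(3) the ADM energy-momentum converges to $(E,-\vec P)$, and the theorem follows.
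\end{proof}

Corollary \ref{CorBondi} follows from the two inequalities and Proposition \ref{PropBondi}.

\subsection{Rigidity; $E=0$}

\begin{proof}[Proof of the second part of Theorem \ref{ThmMain}]
Assume that $n\geq4$ and $E=0$, so that $E_j\to0$. We pass to subsequences without further mention. We also use the interior gradient estimate for \eqref{EqDirichlet}, see \cite[Lemma 2.1]{Eic09}. Together with Schauder theory, it shows that a local bound for $|f_j|$ gives local bounds for all derivatives of $f_j$.

\smallskip
\emph{Step 1. The integral estimate.} We apply Lemma \ref{LemConformal} to $(\gamma_j,X_j,\Phi_j)$. For $V_j\geq0$ we take $|\hat A_j-k|^2_{\hat g_j}$ times a cutoff function that is supported in $D_j'$ and equals $1$ on $D_j\setminus\{r>r_j/4\}$. Let $u_j$ be the minimum of $1$ and the function given by the lemma. Then $0<u_j\leq1$ and
\begin{equation}\label{EqSmall}
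\int_{M_j}\big(|du_j|^2+u_j^2|X_j|^2+u_j^2V_j\big)d\mu^{\gamma_j}\to0.
\end{equation}
By Lemma \ref{LemRadial}, $u_j\to1$ in $L^1_{loc}$ on the end $\{r>r_+\}$.

\smallskip
\emph{Step 2. The solutions do not blow up.} Let $w_j=u_jW_j^{-1/2}\in(0,1]$. By \eqref{EqQ},
\[
dw_j=W_j^{-1/2}\Big(du_j-\frac12u_jq_j\Big)-\frac12w_j\,k\Big(\frac{\nabla f_j}{W_j},\cdot\Big).
\]
By \eqref{EqNorms} and \eqref{EqSmall}, the first term on the right tends to zero in $L^2_{loc}(M^n,g)$. So $w_j$ converges, weakly in $W^{1,2}_{loc}$ and almost everywhere, to a function $w$ with $|dw|_g\leq\frac12|k|_gw$. On the end, $f_j$ and hence $W_j$ are locally bounded, so $w>0$ there. Gr\"onwall's inequality shows that $w$ is positive on all of $M^n$.

Let $D\subset M^n$ be a compact connected smooth domain that contains an open subset of the end, and choose $c>0$ with $w\geq3c$ on $D$. Put
\[
\zeta_j=\min\big\{1,\max\{0,w_j/c-1\}\big\},\qquad F_j=\zeta_j\arctan f_j.
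\]
The measure of $\{w_j<2c\}\cap D$ tends to zero. Hence $\zeta_j\to1$ almost everywhere and $d\zeta_j\to0$ in $L^2(D)$. Where $\zeta_j>0$ we have $W_j\leq c^{-2}$, so
\[
|dF_j|_g\leq\frac{c^{-2}}{1+f_j^2}+2|d\zeta_j|_g\leq c^{-2}\cos^2F_j+2|d\zeta_j|_g.
\]
Thus $F_j$ converges almost everywhere to a Lipschitz function $F$ with $|dF|_g\leq c^{-2}\cos^2F$. On the end we have $|F|<\pi/2$. Since $D$ is connected, $\tan F$ is finite and Lipschitz on all of $D$, and $f_j\to\tan F$ in measure.

The graphs of the $f_j$ have uniformly bounded mean curvature, so they are almost minimizing boundaries with a uniform constant, see \cite[Appendix A]{Eic09}. By the density estimates for such boundaries \cite[Theorem 21.11]{Mag12}, both sides of the graph fill a definite fraction of each small ball centered on it. If $|f_j|$ were unbounded on a compact subset of the interior of $D$, it would therefore tend to infinity on sets of measure bounded from below. This contradicts the convergence in measure.

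Consequently $f_j$ converges in $C^\infty_{loc}(M^n)$ to a function $f$, and $f-r$ is bounded on the end. By \eqref{EqSmall} and the Poincar\'e inequality, $u_j\to1$ in $L^2_{loc}(M^n)$. Using \eqref{EqSmall} again, we conclude that the graph of $f$ has
\begin{equation}\label{EqAk}
\hat A=k,\qquad q=0.
\end{equation}

\smallskip
\emph{Step 3. The metric $\hat g$ is Ricci flat.} We adapt the variational argument of \cite{SY79}. Let $h$ be a smooth symmetric $(0,2)$-tensor supported in a domain $D$ as above, and put
\[
\gamma_{j,t}=\gamma_j+th,\qquad V_{j,t}=\Sc(\gamma_{j,t},X_j)-\Sc(\gamma_j,X_j).
\]
For large $j$ the function $\Phi_j$ is constant on $D$. So $\gamma_{j,t}$, $X_j$, $\Phi_j$ and $V_{j,t}$ satisfy the pointwise hypothesis of Lemma \ref{LemConformal}. By Step 2 we have $|V_{j,t}|\leq C|t|$ for small $t$. Lemma \ref{LemRadial} and the Poincar\'e inequality on $D$ give
\[
\int_D\varphi^2\,d\mu^{\gamma_{j,t}}\leq C\int_{M_j}|d\varphi|^2\,d\mu^{\gamma_{j,t}}
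\]
whenever $\varphi\to0$ at infinity. The constants are independent of $j$ and $t$, so Lemma \ref{LemConformal} applies for all $t$ in a fixed interval around $0$. Writing its solution as $u=1+\varphi$, we obtain
\begin{align*}
\int_DV_{j,t}\,d\mu^{\gamma_{j,t}}&\leq CE_j-2\|d\varphi\|^2_{L^2}+C|t|\big(\|\varphi\|_{L^2(D)}+\|\varphi\|^2_{L^2(D)}\big)\\
&\leq CE_j+Ct^2.
\end{align*}
We let $j\to\infty$. Since $X_j\to0$ smoothly on $D$, this yields
\[
\int_D(R_{\hat g+th}-R_{\hat g})\,d\mu^{\hat g+th}\leq Ct^2
\]
for small $t$ of either sign. The derivative of the left hand side at $t=0$ must therefore vanish. It equals $-\int\langle\operatorname{Ric}_{\hat g},h\rangle\,d\mu^{\hat g}$, so $\operatorname{Ric}_{\hat g}=0$.

\smallskip
\emph{Step 4. The embedding.} The metric $\hat g\geq g$ is complete. By \eqref{EqQ} and \eqref{EqAk} we have $|d\log W|_g\leq|k|_g$, so $W$ varies by a bounded factor on each unit ball of $g$. Since $f-r$ is bounded, the oscillation of $f$ on such a ball is comparable to $r$. Hence $W\to\infty$, and $|df|^2_{\hat g}=1-W^{-2}\to1$ at infinity. Following the gradient lines of $f$ downwards, we see that the region bounded by $S_R$ lies in a $\hat g$-ball of radius $(1+o(1))R$ around a fixed point. Its $\hat g$-volume is
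\[
\int W\,d\mu^g\geq\int_{\Sph}\int_{r_+}^R(1-o(1))\,|\partial_rf|\,r^{n-1}\,dr\,d\mu^\Omega\geq(1-o(1))\frac{\omega_{n-1}}nR^n,
\]
where we integrated by parts and used once more that $f-r$ is bounded. By the Bishop--Gromov theorem, $(M^n,\hat g)$ is isometric to Euclidean space.

The map $x\mapsto(f(x),x)$ therefore embeds $M^n$ as an entire graph in the Minkowski space $(\mathbb R\times M^n,-dt^2+\hat g)$. The induced metric is $\hat g-df\otimes df=g$. Since $\Hess^{\hat g}f=W^{-2}\Hess^gf$, the second fundamental form is
\[
\frac{\Hess^{\hat g}f}{\sqrt{1-|df|^2_{\hat g}}}=\frac{\Hess^gf}W=k.\qedhere
\]
\end{proof}

\appendix

\section{Computations for Wang's asymptotics}

Following \cite{Wan01} and \cite{Lun23}, suppose that $g=(1+r^2)^{-1}dr^2+\sigma_r$, that $|k-b|_b=\Ol(r^{-n})$, and that on $\Sph$
\[
\sigma_r=r^2\Omega+r^{2-n}\mathbf m+\Ol(r^{1-n}),\qquad k|_{TS_r}=r^2\Omega+r^{2-n}\mathbf p+\Ol(r^{1-n}).
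\]
We assume that these estimates persist under $r\partial_r$ and under angular derivatives. With $\mathbf M=\tr^\Omega\mathbf p+\frac{n-2}2\tr^\Omega\mathbf m$ we find
\begin{align*}
H+K&=(n-1)\Big(\frac{\sqrt{1+r^2}}r+1\Big)+\Ol(r^{-n}),\\
H-K&=(n-1)\Big(\frac{\sqrt{1+r^2}}r-1\Big)-\mathbf Mr^{-n}+\Ol(r^{-n-1}).
\end{align*}
Also $\beta=\Ol(r^{1-n})$ as a $1$-form on $\Sph$. Therefore
\[
r\Hc=n-1-\mathbf Mr^{2-n}+\Ol(r^{1-n}),\qquad\alpha=-\frac{r^{2-n}}{n-1}\,d\mathbf M+\Ol(r^{1-n}).
\]
So the data have radiative asymptotics of order $n-2$, and
\[
(E,P^i)=\frac1{(n-1)\omega_{n-1}}\int_{\Sph}(1,x^i)\,\mathbf M\,d\mu^\Omega,
\]
in agreement with \cite[Proposition A.2]{Lun23}.

\section{Computations for Bondi--Sachs asymptotics}\label{AppBondi}

In Bondi--Sachs coordinates $(u,r,\theta^I)$ the spacetime metric is
\[
-Ae^Bdu^2-2e^Bdu\,dr+r^2h_{IJ}(d\theta^I+U^Idu)(d\theta^J+U^Jdu),\qquad\det h=\det\Omega.
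\]
With $\tau=\frac{n-1}2$, the asymptotic conditions of \cite[Section III]{TKS11} are
\begin{equation}\label{EqBondiDecay}
h-\Omega=\Ol(r^{-\tau}),\quad A-1=\Ol(r^{-\tau}),\quad B=\Ol(r^{-2\tau}),\quad U=\Ol(r^{-\tau-1}).
\end{equation}
It is shown there that the vacuum equations near null infinity give finite expansions
\begin{equation}\label{EqBondiExpansion}
A=1+\sum_aA_ar^{-a}-\mathfrak m\,r^{2-n}+o(r^{2-n}),\qquad U=\sum_aU_ar^{-a-1}+\Ol(r^{-n}),
\end{equation}
in which each $A_a$ is orthogonal on $\Sph$ to $1$ and to the $x^i$, and each $U_a$ is the divergence of a trace-free symmetric tensor. By \emph{Bondi--Sachs asymptotics} we mean \eqref{EqBondiDecay} and \eqref{EqBondiExpansion}, locally uniformly in $u$ and persisting under $\partial_u$, $r\partial_r$ and angular derivatives. In our normalization, the Bondi energy-momentum of \cite{TKS11} is
\begin{equation}\label{EqBondiMass}
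\frac1{2\omega_{n-1}}\int_{\Sph}(1,x^i)\,\mathfrak m(u,\cdot)\,d\mu^\Omega.
\end{equation}

\begin{proposition}\label{PropBondi}
The hypersurface $u=u_0+\sqrt{1+r^2}-r$ has radiative asymptotics of order $\frac{n-1}2$. Its mass vector is \eqref{EqBondiMass}, evaluated at $u=u_0$.
\end{proposition}

\begin{proof}
The frame $r\partial_r$, $r^{-1}\partial_u$, $r^{-1}\partial_I$ has bounded structure functions. In this frame the Minkowski metric is uniformly non-degenerate, and the conormal $r\,d(u-\sqrt{1+r^2}+r)$ is uniformly timelike. Both have bounded components with bounded frame derivatives. By \eqref{EqBondiDecay}, the components of the spacetime metric and their frame derivatives differ from the Minkowskian ones by $\Ol(r^{-\tau})$. In Minkowski space the hypersurface is a unit hyperboloid, so condition (1) of Definition \ref{DefRadiative} follows.

A sphere of constant $u$ and $r$ has area radius $r$ and future null normals
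\[
L=\partial_r,\qquad\underline L=e^{-B}\big(2\partial_u-2U^I\partial_I-A\partial_r\big),\qquad\langle L,\underline L\rangle=-2.
\]
Since $\det h=\det\Omega$, their expansions are $\frac{n-1}r$ and $-\frac{n-1}rQ$, where
\[
Q=e^{-B}\Big(A+\frac{2r}{n-1}\diver^\Omega U\Big).
\]
Let $\mathbf n$ be the future unit normal of the hypersurface. Then $\mathbf n+\nu=e^sL$ and $\mathbf n-\nu=e^{-s}\underline L$ for some function $s$. Thus
\[
H+K=e^s\,\frac{n-1}r,\qquad H-K=e^{-s}\,\frac{n-1}r\,Q,\qquad\beta_I=\partial_Is-\frac12\langle\nabla_IL,\underline L\rangle.
\]
In particular the sphere is untrapped for large $r$, and $\vartheta=s-\frac12\log Q$. Evaluating the Christoffel symbols in the last term, we get
\[
\Hc=\frac{n-1}r\sqrt Q,\qquad\alpha_I=\frac12\partial_I(B+\log Q)-\frac12e^{-B}r^2h_{IJ}\partial_rU^J.
\]
So $\eps(S_r)=\Ol(r^{-\tau})$, which is condition (2). Up to terms of order $r^{-2\tau}=r^{1-n}$ we have
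\begin{align*}
1-\sqrt Q&=\frac{1-A}2-\frac r{n-1}\diver^\Omega U,\\
\alpha_I&=\frac12\partial_IA+\frac r{n-1}\partial_I\diver^\Omega U-\frac{r^2}2\Omega_{IJ}\partial_rU^J.
\end{align*}
We insert these expressions into Definition \ref{DefSphere}. The integral of $\diver^\Omega U$ vanishes. So does that of $x^i\diver^\Omega U_a$, because $\Hess^\Omega x^i=-x^i\Omega$. The terms involving $U$ therefore contribute only $\Ol(r^{-1})$, and
\[
\big(E(S_r),P^i(S_r)\big)=\frac{r^{n-2}}{2\omega_{n-1}}\int_{\Sph}(1,x^i)(1-A)\,d\mu^\Omega+\Ol(r^{-1}).
\]
Along the hypersurface $u\to u_0$ as $r\to\infty$. By \eqref{EqBondiExpansion}, the right hand side converges to \eqref{EqBondiMass}.
\end{proof}

\end{document}
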